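# The isotopy classification of nonsingular closed 1-forms in high dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify up to isotopy the nonsingular closed 1-forms in any cohomology class, rational or not, on any closed manifold of dimension at least 10. The complete invariant lies in the Hatcher–Wagoner group modulo one half of its Nil part, and every value occurs. More generally, we determine the homotopy groups of the space of such forms in the concordance stable range.

## 1. Introduction

Let $M$ be a closed connected smooth $n$-manifold, $\alpha$ a nonsingular closed 1-form, and $u=[\alpha]\in H^1(M;\mathbb R)$. Let $\mathcal N_u$ be the space of nonsingular closed forms in the class $u$. By Moser's argument, $\pi_0\mathcal N_u$ is the set of their isotopy classes.

**Previous results.** For $n\ge 6$, the existence problem for nonsingular forms was solved by Farrell [F] for rational classes and by Latour [Lat] in general. For $n=3$, Laudenbach and Blank [LB] proved that $\mathcal N_u$ is connected. In high dimensions, the connection with pseudo-isotopy goes back to Laudenbach [Lau] for fibrations and to Sikorav [Si] for tori. Steimle [St] treated uniqueness of topological fibrations after stabilization.

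Moraga Ferrándiz [MF] proposed that the general isotopy problem should have a $K$-theoretic obstruction in the spirit of Hatcher–Wagoner. As a first step he eliminated centers from paths of closed forms. Homoclinic bifurcations, which complicate that approach, are studied in [LM]. To my knowledge no complete obstruction was known for general $(M,u)$. We construct one.

**The result.** Let $\mathcal C(M)$ be the space of functions $g:M\times\mathbb R\to\mathbb R$ without critical points that equal the coordinate $t$ off a compact set. This is Cerf's model of the pseudo-isotopy space. In the range considered below, $\pi_j\mathcal C(M)\cong\pi_{j+2}\mathrm{Wh}^{\mathrm{Diff}}(M)$ [I2, WJR]. With $\pi=\pi_1M$, there is an exact sequence [HW, I1]
$$\mathrm{Wh}_3(\pi)\to \mathrm{Wh}_1^+(\pi;\mathbb Z/2\oplus\pi_2M)\to\pi_0\mathcal C(M)\to \mathrm{Wh}_2(\pi)\to0 .$$

Call two 1-forms *compatible* if no convex combination of them has a zero. Equivalently, some vector field is positive on both. Let $\mathcal C^\pm\subset\mathcal C(M)$ consist of the $g$ with $dg$ compatible with $\pm\alpha$. Let $P_j^\pm\subset\pi_j\mathcal C(M)$ be the image of $\pi_j\mathcal C^\pm$. The duality involution $\bar g(x,t)=-g(x,-t)$ exchanges $P_j^+$ and $P_j^-$.

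Let $\Gamma=u(\pi_1M)\cong\mathbb Z^k$, and let $M_m\to M$ be the cover with group $\Gamma/m\Gamma$. Put
$$\mathrm{Nil}_j=\{x\in\pi_j\mathcal C(M): x\text{ lifts to }0\text{ on }M_m\text{ for all large }m\}.$$

**Theorem A.** *Let $j\ge0$ and $n\ge\max(2j+10,\,3j+8)$.*

1. *There is an isomorphism (a bijection if $j=0$)*
$$\tau:\pi_j(\mathcal N_u,\alpha)\xrightarrow{\ \cong\ }\pi_j\mathcal C(M)/P_j^+ .$$
2. $\mathrm{Nil}_j=P_j^+\oplus P_j^-$.

*Hence there is an exact sequence, whose outer terms depend only on $M$ and $\ker u$:*
$$0\to \mathrm{Nil}_j/(x\sim\bar x)\to\pi_j\mathcal N_u\to\pi_j\mathcal C(M)/\mathrm{Nil}_j\to0 .$$

The invariant has a direct description. Write $\alpha'=\alpha+df$ with $f<0$. On $W=\{0\le t\le -f(x)\}\cong M\times[0,1]$, the form $\alpha-dt$ restricts to $\alpha$ on the bottom and to $\alpha'$ on the top. We show that there is a function $g$ on $W$, equal to $0$ on the bottom and $1$ on the top, with $dg$ compatible with $\alpha-dt$. Then $\tau(\alpha')=[g]$.

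**Corollary B.** *Let $n\ge10$ and $\alpha'\in\mathcal N_u$.*

1. *$\mathcal N_u$ has infinitely many components. So the Laudenbach–Blank theorem fails for every such $M$ and $u$.*
2. *$\alpha$ and $\alpha'$ are isotopic if and only if there are arbitrarily small closed forms $\eta$, with periods vanishing on $\ker u$, such that $\alpha+\eta$ and $\alpha'+\eta$ have rational periods and are isotopic.*
3. *The image of $\tau(\alpha')$ in $\pi_0\mathcal C(M)/\mathrm{Nil}_0$ vanishes if and only if $\alpha$ and $\alpha'$ become isotopic on $M_m$ for all large $m$.*

We do not treat dimensions 4 to 9. We also do not compare the target of $\tau$ with the $K$-theory of the Novikov ring.

**Method.** Two exact sequences (§6) relate nonsingular forms, pseudo-isotopies and foliated $h$-cobordisms. The main work is a corrugation lemma (§4) and a foliated version of Igusa's stability theorem (§5). Both use circle-valued functions that vary quickly across the leaves and slowly along them.

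The corrugation is in the spirit of Thurston and Gromov, and of Siebenmann's relaxation. The induction in §5 is modelled on decomposition arguments in coarse topology [GTY]. Recognizing Nil elements by transfers is an idea of Farrell.

## 2. Conventions and quoted theorems

Spaces are probed by smooth families over compact manifolds, with supports in a common compact set. Constructions involving a large constant are performed on such families. We suppress choices from nonempty convex sets.

If $X$ is a complete vector field with $\alpha(X)=1$ and flow $\varphi$, the *shear* $(x,w)\mapsto(\varphi_{b(w)}x,w)$ pulls $\alpha$ back to $\alpha+db$. We also call $t\mapsto t+b$ a shear, where $b$ is a function of the other variables. Scaling $b$ joins any shear to the identity.

We use two theorems. Recall that $h$-cobordisms are stabilized by multiplying with an interval and rounding corners, and functions by adding the square of a new variable.

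**(I) Igusa [I2].** For a compact manifold $L$ with $\dim L\ge\max(2\ell+7,3\ell+4)$, stabilization $\mathcal C(L)\to\mathcal C(L\times I)$ is $\ell$-connected. Here pseudo-isotopies are taken relative to $\partial L$, and $\mathcal C(L)$ is the loop space of the space of $h$-cobordisms on $L$.

**(B) The bounded $s$-cobordism and realization theorems [AM].** Let $L$ be a countable disjoint union of compact manifolds of the same dimension $\ge5$, with a proper map to $\mathbb R^d$. Consider $h$-cobordisms on $L$ that are products over $\partial L$, with an extension of this map. One is *bounded* if it has deformation retractions onto both ends whose tracks have uniformly bounded diameter in $\mathbb R^d$.

Up to bounded diffeomorphism rel $L$, these are classified by their torsion in the bounded Whitehead group, and every torsion occurs. No condition on local fundamental groups is needed. (As usual, the smooth statement follows from the PL one by the product structure theorem of smoothing theory.) We use two consequences:

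* Bounded $h$-cobordisms have bounded inverses.
* Stabilization is a bijection between bounded isomorphism classes on $L$ and on $L\times I$.

## 3. Foliated $h$-cobordisms

### 3.1 Definitions

Let $Q$ be a manifold without boundary, of dimension at least 6, and $\omega$ a nonsingular closed form on it. Say that $(Q,\omega)$ has *type* $k\ge1$ if $\omega=a^*u$, where $a:Q\to T^k$ is smooth and $u$ is a linear form on $\mathbb R^k$ that is injective on $\mathbb Z^k$. An exact summand of $\omega$ can be absorbed into $a$. In particular $(M,\alpha)$ has type $\operatorname{rank}\Gamma$.

A *foliated $h$-cobordism* on $Q$ is a cobordism $W$ from $\partial_0W=Q$ to $\partial_1W$, with a closed form $\gamma$ extending $\omega$, such that:

* off a compact set, $(W,\gamma)$ is identified with $(Q\times[0,1],\omega)$;
* $\gamma$ and $\gamma|_{\partial_1W}$ are nonsingular;
* $W$ has strong deformation retractions onto $\partial_0W$ and $\partial_1W$ whose tracks lie in leaves and are vertical off a compact set.

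Composing $a$ with the retraction onto $Q$ extends $a$ to $W$, with $\gamma=a^*u$. We write $X$ for a vector field on $W$ that is tangent to the boundary, satisfies $\gamma(X)=1$, and is pulled back from $Q$ off a compact set. If $X$ is complete, any deformation retraction can be made leafwise by moving its tracks along $X$.

Let $\mathcal F(Q)$ be the classifying space of families of foliated $h$-cobordisms. Such families are locally trivial by Moser's argument. So $\mathcal F(Q)$ is a disjoint union of spaces $B\mathrm{Aut}(W,\gamma)$. Open inclusions induce maps of these spaces.

We often attach $Q\times(-\infty,0]$ below $W$ and regard $W$ as a compactly supported modification of a half-space $(Q\times(-\infty,0],\omega)$. A *defining function* is then a function $g:W\to(-\infty,0]$ that equals $t$ off a compact set and vanishes exactly on $\partial W$, with $dg\neq0$ there. Set
$$\sigma W=\{(y,s)\in W\times\mathbb R: g(y)+s^2\le0\},$$
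with the pulled-back form. An isomorphism $x:W\to W'$ induces
$$(y,s)\mapsto\Big(xy,\ s\sqrt{g'(xy)/g(y)}\Big).\tag{1}$$
So $\sigma$ is functorial and independent of $g$. It is the usual stabilization, and it gives a map $\sigma:\mathcal F(Q)\to\mathcal F(Q\times\mathbb R)$.

Suppose $V$ goes from $Q'$ to $Q$, and $W\in\mathcal F(Q\times\mathbb R)$. Let $V\cdot W\in\mathcal F(Q'\times\mathbb R)$ be obtained by attaching $W$ along a leafwise bicollar of $Q$ in $\partial\sigma V$. As for ordinary $h$-cobordisms, this is an action of the composition of cobordisms, and $V\cdot\sigma V'\cong\sigma(V\cup V')$, naturally in families.

### 3.2 Slices

By Kronecker's theorem there are real numbers $N_i\to\infty$ and integral linear forms $v_i$ with
$$v_i-N_iu\to0 .$$
We may prescribe the class of $v_i$ modulo any integer $m$. Put $\theta_i=v_i\circ a$, with values in $\mathbb R/\mathbb Z$. Then $d\theta_i-N_i\gamma\to0$ uniformly on compact sets. All statements below concern large $i$.

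A sequence of families of paths is *bounded* if their images under $a$, lifted to $\mathbb R^k$, have uniformly bounded diameter. Along such paths
$$\Delta\theta_i=N_i\textstyle\int\gamma+o(1).\tag{2}$$
For an isomorphism $\psi$ of cobordisms, let $\Delta a$ be the lift of $a\psi-a$ to $\mathbb R^k$ that vanishes on the bottom. A sequence of isomorphisms is *bounded* if $\Delta a$ is uniformly bounded. If $\psi$ preserves the forms, then $u(\Delta a)=0$.

Call homotopies and isomorphisms *small* if they change $\theta_i$ by $o(1)$. Thus **bounded leafwise homotopies and bounded form-preserving isomorphisms are small**. This applies in particular to any compact family of them that does not depend on $i$.

All our constructions are products outside a compact set $K\subset Q$ independent of $i$. We enlarge $K$ slightly when necessary, and shrink $Q$ to a relatively compact neighbourhood of $K$, on which $\theta_i$ is a submersion. The flow of $X$ is used only near $K$ and for times $O(1/N_i)$, so it need not be complete.

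The *slices* are $F_i=\theta_i^{-1}(0)\subset Q$ and $W_i=\theta_i^{-1}(0)\subset W$. We write $F_\bullet$ and $W_\bullet$ for these sequences. Small homotopies and isomorphisms can be projected along $X$ to the slices. Therefore $W_\bullet$ is a bounded $h$-cobordism on $F_\bullet$. Likewise, compact families of isomorphisms give bounded families of isomorphisms of slices. Slicing commutes with $\sigma$.

Theorem (B) applies to this notion of boundedness. Indeed, $a$ maps $F_i$ to $v_i^{-1}(0)$, a union of flat tori with lattice $\ker v_i\cap\mathbb Z^k$. Their injectivity radii tend to infinity, because $v_i/N_i\to u$ and $u$ is injective on $\mathbb Z^k$. Using reduced lattice bases, these tori are uniformly bi-Lipschitz to products of round circles in $\mathbb R^{2k-2}$. Place the components far apart in $\mathbb R^{2k-1}$, and take for $L$ the union of compact neighbourhoods of $F_i\cap K$ in $F_i$.

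### 3.3 From slices back to foliations

Let $U$ be a bounded $h$-cobordism on $F_\bullet$. Extend $a$ over $U$ by its retraction. Define
$$\Sigma U=(U\times\mathbb R,\ a^*u+dz),\qquad \vartheta=N_iz .$$
Paths in $U$ lift uniquely to leafwise paths in $\Sigma U$. An isomorphism $\psi$ lifts to the form-preserving map
$$(y,z)\mapsto(\psi y,\ z-u(\Delta a(y))).\tag{3}$$
Since $v_i\circ a=0$ on $U$, lifts of bounded paths and isomorphisms change $\vartheta$ by $o(1)$.

Near $K$, over any $\vartheta$-interval of length less than 1, the flow of $X$ embeds $\Sigma F_i$ in $Q$ and $\Sigma W_i$ in $W$. These embeddings preserve the forms, and $\theta_i=\vartheta+o(1)$. Consequently, **a bounded trivialization of $W_\bullet$ gives a small foliated trivialization of $W$ over any such interval.**

We also use the following patching principle.

**(P)** Suppose that small leafwise deformations to the bottom (or top) are given over overlapping $\theta_i$-intervals, with overlaps of fixed width. Cut off their time parameters by functions of $\theta_i$ and perform them in succession. This gives a small leafwise deformation over the union. Away from the overlaps it has the original tracks.

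Finally, let $\mu$ be the first return map of $X$ to $F_i$. It preserves boundedness of paths, so it acts on bounded $h$-cobordisms. A bounded isomorphism $U\cong\mu^*U$ is an extension of $\mu$ to $U$ for which $\Delta a$ is bounded. Here $\Delta a$ extends the displacement of $\mu$ along the flow, so $v_i(\Delta a)=1$.

Its lift (3) changes $\vartheta$ by $-1+o(1)$. The quotient of $\Sigma U$ by this lift, extended as a product away from $K$, is a cobordism on $Q$ with a closed form. By (P) it is a foliated $h$-cobordism. We call it the *mapping torus*. The construction works in compact families, and the mapping torus of $W_\bullet$ with its own return map is $W$.

## 4. Flushing and corrugation

Call a vector field on a cobordism *admissible* if it points inward along $\partial_0$, points outward along $\partial_1$, and is a positive constant multiple of $\partial_t$ off a compact set. A *flush* is a time-dependent admissible field $Z_\lambda$, $\lambda\in[0,1]$, with no orbit defined on all of $[0,1]$. In other words, every point is carried out through the top.

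A limit of orbits defined on $[0,1]$ is again such an orbit. So being a flush is stable under small perturbations, and under inserting short transitions in time. A flush concatenated with any admissible fields is, after rescaling time, a flush.

**Lemma 1.** *Every compact family of foliated $h$-cobordisms has a smooth family of leafwise flushes that are 1-periodic in time.*

*Proof.* Consider first a single $W$. By (B),
$$W_\bullet\cong W_\bullet\cup W_\bullet^{-1}\cup W_\bullet .$$
So $W_\bullet$ is covered by a bounded collar of its bottom and a bounded collar of its top. Push along the first collar until everything lies in the second, then push out along the second. Add a sufficiently small admissible field and adjust the vertical speed in the product region. This gives flushes of the $W_i$ all of whose orbits are bounded.

Lift them to leafwise fields on $\Sigma W_i$. Their orbits are small. Fix $i$ so large that $\theta_i$ varies by less than $0.01$ along them. Choose a leafwise admissible field $Z'$ on $W$ that agrees with the lifted field on $\{|\theta_i|\le0.4\}$.

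An orbit of $Z'$ that meets $\{|\theta_i|\le0.3\}$ is, in both time directions, an orbit of the lifted field. So it is not defined on all of $[0,1]$. Construct $Z''$ in the same way around $\theta_i=\tfrac12$. The concatenation of $Z'$ and $Z''$ is a flush, because a surviving orbit would at the junction time avoid both $\{|\theta_i|\le0.3\}$ and $\{|\theta_i-\frac12|\le0.3\}$.

For a family, local triviality gives flushes over the members of a finite open cover of the parameter space. Shrink the cover, and extend these flushes by cutoffs to admissible leafwise fields over the whole family. Concatenate the extensions, and insert short transitions to make the result smooth and periodic. ∎

**Lemma 2.**

(a) *Every foliated $h$-cobordism is invertible.*

(b) *Let $(Q,\omega)=(M\times\mathbb R^r,\alpha)$. Every compact family $(W,\gamma)$ in $\mathcal F(Q)$ has a family of defining functions $g$ with $dg$ compatible with $\gamma$. The same holds with $-\gamma$.*

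*Proof.* (a) Attach infinite collars to both ends of $W$, and extend a leafwise flush to point upward on them. Its time-one map $\psi$ preserves $\gamma$ and carries $W$ into the upper collar. Let $W'$ be the region between $\partial_1W$ and $\psi(\partial_0W)$. The images under $\psi$ of the lower and upper collars show that $W\cup W'$ and $W'\cup\psi(W)$ are foliated products. Being invertible, $W'$ is covered by leafwise collars of its two ends, so it has the required retractions.

(b) Take $X$ on $Q$ to be pulled back from $M$. Fix the periodic flushes $Z$ of Lemma 1, and set
$$Y_i(y)=X(y)+N_i\,Z_{\theta_i(y)}(y).$$
Then $\gamma(Y_i)=1$, and $Y_i$ points inward on $\partial_0W$ and outward on $\partial_1W$. Since $d\theta_i-N_i\gamma\to0$, we have
$$d\theta_i(Y_i/N_i)\to1,\qquad Y_i/N_i-Z_{\theta_i}\to0$$
uniformly.

Suppose that for infinitely many $i$ some orbit of $Y_i$, in some member of the family, stays in $W$ for an infinite time. It contains a segment along which $\theta_i$ runs from $0$ to $1$. We may take these segments in a fixed compact set. By Arzelà–Ascoli, a subsequence converges to an orbit of $Z$ defined on $[0,1]$. This is impossible.

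So for large $i$ every orbit of $Y_i$ runs from $\partial_0W$ to $\partial_1W$. Normalized flow time gives a function $g$ with $Y_ig>0$. Rescaling along orbits makes it standard near $\partial_0W$, and it is standard off a compact set. As $Y_i$ is positive on $dg$ and on $\gamma$, they are compatible. For the last assertion replace $\gamma$ by $-\gamma$. ∎

## 5. Foliated stability

**Theorem 3.** *If $\ell\ge0$ and $\dim Q-1\ge\max(2\ell+7,3\ell+4)$, then $\sigma:\mathcal F(Q)\to\mathcal F(Q\times\mathbb R)$ is $\ell$-connected.*

*Proof.* First let $(Q,\omega)=(F\times J,dz)$, with $J$ an open interval. A foliated $h$-cobordism is then a bundle over $J$ of compactly supported $h$-cobordisms on $F$, trivialized near the ends of $J$. So $\mathcal F(Q)$ is the compactly supported pseudo-isotopy space of $F$. The claim follows from (I) by exhausting $F$.

In general we induct on the type $k$. Fix a map
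$$(D^j,\partial D^j)\to(\mathcal F(Q\times\mathbb R),\mathcal F(Q)),\qquad j\le\ell,$$
where $\sigma$ is regarded as an inclusion. We must compress it into $\mathcal F(Q)$.

**Boxes.** Choose open sets $K\subset O_1\Subset O_2\Subset Q$. Using the coordinate $\vartheta$ on $\Sigma F_i$, define open subsets of $Q$:
$$A=(F_i\cap O_2)\times(-0.4,0.4),\qquad B=(F_i\cap O_2)\times(0.1,0.9),$$
$$S=(F_i\cap O_1)\times\big((0.15,0.35)\cup(0.65,0.85)\big).$$
For large $i$ we have $S\subset A\cap B$.

The form on these boxes is $a^*u+dz$, with $a$ taking values in $v_i^{-1}(0)$. If $k=1$ they are products of the kind just treated. If $k\ge2$ they have type $k-1$. So the theorem holds for $A$, $B$ and $S$.

Let $\mathcal G$ be the homotopy pushout of $\mathcal F(A)\leftarrow\mathcal F(S)\to\mathcal F(B)$. Let $\mathcal G'$ be the same pushout for the products with $\mathbb R$. By the gluing lemma for $\ell$-connected maps, $\mathcal G\to\mathcal G'$ is $\ell$-connected. It therefore suffices to lift our map to $(\mathcal G',\mathcal G)$, for one value of $i$.

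Put $J_0=[-0.2,0.2]$ and $J_1=[0.3,0.7]$. Suppose $W\in\mathcal F(Q)$ has small retractions. By a trivialization over $J_0$ or $J_1$ we mean a small foliated trivialization over a fixed neighbourhood of that $\theta_i$-interval, standard outside $K$. Then:

* a trivialization over $J_0$ makes $W$ an element of $\mathcal F(B)$;
* a trivialization over $J_1$ makes $W$ an element of $\mathcal F(A)$;
* both together make $W$ an element of $\mathcal F(S)$ that maps to these two elements.

In each case (P) supplies the required retractions. The same holds on $Q\times\mathbb R$, compatibly with $\sigma$.

If $j\ge1$, we may assume that the base point of $\partial D^j$ maps to the trivial cobordism. Indeed, by Lemma 2(a), stacking with an inverse is an equivalence compatible with $\sigma$, and it replaces $Q$ by another manifold of type $k$.

**The case $j\ge2$.** After looping, our map is a family $x_p$, $p\in D^{j-1}$, of automorphisms of the trivial cobordism on $Q\times\mathbb R$. Over $\partial D^{j-1}$ they are stabilizations. This family is compact, hence small.

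Give the trivial cobordism the trivialization $x_p$ over $J_0$ and the identity over $J_1$. This is a point of $\mathcal F(S\times\mathbb R)$. The identity joins it to the base point in $\mathcal F(A\times\mathbb R)$, and $x_p$ joins it to the base point in $\mathcal F(B\times\mathbb R)$. We obtain a loop in $\mathcal G'$ that maps to the loop $x_p$. For $p\in\partial D^{j-1}$ it comes from $\mathcal G$. This is the required lift.

**The case $j=1$.** Our map consists of $V\in\mathcal F(Q)$ and a trivialization $x$ of $\sigma V$. Slicing shows that $\sigma V_\bullet$ is boundedly trivial. By (B), so is $V_\bullet$. By §3.3, $V$ has a trivialization $y$ over $J_0$, which lifts $V$ to $\mathcal F(B)$.

Give $\sigma V$ the trivialization $\sigma y$ over $J_0$ and $x$ over $J_1$. This point of $\mathcal F(S\times\mathbb R)$ maps to the stabilization of $(V,y)$ in $\mathcal F(B\times\mathbb R)$. In $\mathcal F(A\times\mathbb R)$, it is joined to the base point by $x$. This is the required lift.

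**The case $j=0$.** Let $W\in\mathcal F(Q\times\mathbb R)$. By (B) there is a bounded $h$-cobordism $U$, ending at $F_\bullet$, such that $U\cdot W_\bullet$ is boundedly trivial. It is unique up to bounded isomorphism rel $F_\bullet$. The return map of $W$ gives $W_\bullet\cong\mu^*W_\bullet$, so uniqueness gives $U\cong\mu^*U$.

The mapping torus of $U$, formed upside down, is a foliated $h$-cobordism $V$ from some $Q'$ to $Q$. Over each interval of length less than 1, $V\cdot W$ is $\Sigma(U\cdot W_\bullet)$. So it has small trivializations over all such intervals. By (P) it comes from $\mathcal F(B'\times\mathbb R)$, where $B'\subset Q'$ is the box corresponding to $B$.

The theorem holds for $B'$. Hence $V\cdot W\cong\sigma V'$ for some $V'$, and $W\cong\sigma(V^{-1}\cup V')$ by Lemma 2(a). ∎

## 6. Two exact sequences

For a nonsingular closed form $\omega$ on a manifold $E$, put
$$N(E,\omega)=\{f\in C_c^\infty(E):\omega+df\text{ is nonsingular}\}.$$
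We also refer to its elements by the forms $\omega+df$. Let $Q_r=M\times\mathbb R^r$ and $E_r=Q_r\times\mathbb R$, with coordinates $(x,s,t)$, and let $q=|s|^2$. Define
$$\mathcal N_r=N(Q_r,\alpha+dq),\qquad \mathcal C_r=N(E_r,dt+dq),\qquad\mathcal F_r=\mathcal F(Q_r,\alpha).$$
Let $\mathcal C_r^\pm\subset\mathcal C_r$ consist of the forms compatible with $\pm\alpha$.

Then $\mathcal N_0\cong\mathcal N_u\times\mathbb R$ and $\mathcal C_r\simeq\mathcal C(M\times D^r)$. Juxtaposition in the $t$-direction makes $\mathcal C_r$ and $\mathcal C_r^\pm$ into $H$-spaces. On $\mathcal C_r$ it corresponds to composition of pseudo-isotopies, so $\pi_0\mathcal C_r$ is a group.

On $\mathcal N_r$, $\mathcal C_r$ and $\mathcal C_r^\pm$, stabilization is $\sigma f=\chi(s')f$. Here $s'$ is the new variable, and $\chi$ is a cutoff with $|\chi'|\le1$ that equals 1 on $[-R,R]$, where $R>\max|f|$. The derivative $2s'+\chi'f$ vanishes only at $s'=0$. So $\sigma$ preserves nonsingularity and compatibility.

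**Proposition 4.** *For all $j,r\ge0$ there is an exact sequence of groups, compatible with $\sigma$:*
$$0\to\pi_j\mathcal C_r^+\to\pi_j\mathcal C_r\xrightarrow{\,e\,}\pi_j\mathcal N_{r+1}\to0 .$$

*Proof.* Put $\beta_0=dt+dq$ and $\gamma_0=\alpha+dq$. For $\lambda\ge0$, let $\mathcal P_\lambda$ be the space of compatible pairs
$$(\beta,\gamma)\in N(E_r,\beta_0)\times N(E_r,\gamma_0+\lambda\beta_0).$$
Shears identify every $\mathcal P_\lambda$ with $\mathcal P_0$. So $\mathcal P_0\to\bigcup_\lambda\mathcal P_\lambda$ is an equivalence.

The projection $\bigcup_\lambda\mathcal P_\lambda\to\mathcal C_r$ is also a weak equivalence. A compact family of forms $\beta$ lifts to $(\beta,\gamma_0+\lambda\beta)$ for large $\lambda$. Any other lift $(\beta,\gamma)$ deforms to this one: first move $\gamma$ to $\gamma+\lambda\beta$, then interpolate linearly. Thus $\mathcal P_0\simeq\mathcal C_r$.

The other projection $\mathcal P_0\to N(E_r,\gamma_0)$ is a fibration. Indeed, Moser's argument realizes a deformation of $\gamma$ by a compactly supported isotopy, and this isotopy carries $\beta$ along. Shears identify the base with $\mathcal N_{r+1}$ and the fibre with $\mathcal C_r^+$. This defines $e$. Stabilizing both forms shows that $e$ commutes with $\sigma$.

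A compact family of forms $\gamma$ makes $Q_r\times[-R,R]$ a family of foliated $h$-cobordisms. By Lemma 2(b) it has compatible functions $g$.

Near a boundary on which $\gamma$ is nonsingular, a compatible function can be deformed to agree with any given defining function. To do so, interpolate in a thin collar, keeping the differential close to the conormal direction. We call this *normalizing*. After normalizing, $g$ extends by $t$ to $E_r$. Here we have used shears to remove $q$.

So every compact family in the base lifts to $\mathcal P_0$. The projection is an $H$-map for juxtaposition, and $\pi_0\mathcal P_0$ is a group. Hence $e$ is onto in every degree, and the long exact sequence breaks up as stated. ∎

Replacing $\alpha$ by $-\alpha$ shows that $\pi_j\mathcal C_r^-$ is also a group that injects into $\pi_j\mathcal C_r$.

Using shears, write the trivial element of $\mathcal F_r$ as $(\{t+q\le0\},\alpha-dt)$, and regard $\mathcal C_r^\pm$ as defined by compatibility with $\pm(\alpha-dt)$. For $f\in\mathcal N_r$ put
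$$W_f=\big(\{t+q+f\le0\},\ \alpha-dt\big)\in\mathcal F_r .$$
On its boundary the form is $\alpha+dq+df$. It has the defining function $g_f=t+q+\rho(t)f$, where $\rho$ is a slowly varying cutoff equal to 1 on a large interval. In particular $\partial_tg_f>0$.

**Proposition 5.** *The group $\pi_j\mathcal C_r^-$ acts freely on $\pi_j\mathcal N_r$, and $f\mapsto W_f$ identifies the orbit set with $\pi_j\mathcal F_r$. The action and this map are compatible with $\sigma$.*

*Proof.* Let $\mathcal T_r$ classify triples $(W,\gamma,g)$, where $(W,\gamma)\in\mathcal F_r$ and $g$ is a defining function with $dg$ compatible with $-\gamma$. It fibres over $\mathcal F_r$. The fibre is the space $\mathcal C^-(W)$ of such functions.

*Step 1: the map $f\mapsto(W_f,g_f)$ is an equivalence $\mathcal N_r\to\mathcal T_r$.* Given a triple, choose $Y$ with $\gamma(Y)=-1$ and $Yg>0$, equal to $\partial_t$ off a compact set. This is a convex choice. Every orbit comes from $t=-\infty$ and ends on $\partial W$.

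Following orbits from $t=-\infty$ gives an embedding $\Phi:W\to E_r$ that carries $Y$ to $\partial_t$. It carries $\gamma$ to $\alpha-dt$, because the flows preserve these forms. Its image is $W_f$ for a unique $f\in\mathcal N_r$. The function $g\Phi^{-1}$ increases with $t$, so it deforms linearly to $g_f$. This gives a homotopy inverse.

*Step 2: the fibres.* An element $h\in\mathcal C_r^-$ acts on $\mathcal T_r$, over $\mathcal F_r$, by
$$g\mapsto g+h_T,\qquad h_T(x,s,t)=h(x,s,t+T),\quad T\gg0 .$$
We claim that each orbit map $\mathcal C_r^-\to\mathcal C^-(W)$ is an equivalence. By Step 1 we may take $(W,g)=(W_f,g_f)$.

Let $D(f)$ be the space of functions on $E_r$ whose differential is compatible with $dt-\alpha$, which equal $t+q$ for $t\ll0$ or $|s|\gg0$, and which equal $t+q+f$ for $t\gg0$. Normalization near $\partial W_f$ and downward translation give $\mathcal C^-(W_f)\simeq D(f)$.

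Appending slow interpolations between $t+q$ and $t+q+f$ at large $t$ gives maps $D(0)\rightleftarrows D(f)$. They are homotopy inverse, because the condition $\partial_tg>0$ is convex and implies compatibility. Finally $D(0)=\mathcal C_r^-$, and the composite equivalence is the orbit map.

*Step 3: the orbits.* By Lemma 2(b), every map of a sphere or a point to $\mathcal F_r$ lifts to $\mathcal T_r$. By Step 2, the group $\pi_0\mathcal C_r^-$ moves the base point of the lift into any prescribed component of the fibre. So $\mathcal T_r\to\mathcal F_r$ is onto on components, and on homotopy groups at every base point. The first assertion now follows from the long exact sequence.

*Step 4: stabilization.* Triples are stabilized by $(W,g)\mapsto(\sigma W,g+s'^2)$. The stabilization of $(W_f,g_f)$ and the triple $(W_{\sigma f},g_{\sigma f})$ are both given by functions $t+q+s'^2+\zeta(s',t)f$, with $\zeta$ a slow cutoff. Linear interpolation of $\zeta$ joins them, since the $s'$-derivative vanishes only at $s'=0$.

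For the action, formula (1) identifies the stabilization of $g+h_T$ with the function
$$g+s'^2+(1+s'^2/g)\,h_T\qquad\text{on }\{g+s'^2\le0\}.$$
Interpolate linearly between $1+s'^2/g$ and $\chi(s')$. For large $T$ the $s'$-derivative again vanishes only at $s'=0$, where nothing changes. So compatibility is preserved throughout. ∎

### Proof of Theorem A(1)

By (I) and Theorem 3, with $\ell=j+1$, the map $\sigma$ is bijective on $\pi_j\mathcal C_r$ and on $\pi_j\mathcal F_r$ for all $r\ge0$. We deduce the following, in turn, for all $r$.

1. $\sigma$ is injective on $\pi_j\mathcal C_r^\pm$, because these groups embed in $\pi_j\mathcal C_r$.
2. $\sigma$ is injective on $\pi_j\mathcal N_r$, by item 1 and Proposition 5.
3. $\sigma:\pi_j\mathcal C_r^+\to\pi_j\mathcal C_{r+1}^+$ is onto. Write a given element as $\sigma x$ with $x\in\pi_j\mathcal C_r$. Then $\sigma e(x)=e(\sigma x)=0$. So $e(x)=0$ by item 2, and $x\in\pi_j\mathcal C_r^+$. Applying this to $-\alpha$ gives the same for $\mathcal C_r^-$.
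4. $\sigma:\pi_j\mathcal N_r\to\pi_j\mathcal N_{r+1}$ is onto, by item 3 and Proposition 5.

Thus we obtain the isomorphism
$$\tau:\ \pi_j\mathcal N_0\xrightarrow{\ \sigma\ }\pi_j\mathcal N_1\xleftarrow{\ e\ }\pi_j\mathcal C_0/P_j^+ .\qquad∎$$

The next lemma gives the description of $\tau$ stated in the introduction.

**Lemma 6.**

(a) *Let $f$ be a based family in $\mathcal N_0$. Let $g^+$ be a based family of defining functions on $W_f$ with $dg^+$ compatible with $\alpha-dt$. Normalize $g^+$ and extend it by $g_f$ to $M\times\mathbb R$. Then $\tau[f]=[g^+]$.*

(b) *For $y\in\pi_j\mathcal C_0^-$ we have $\tau(y\cdot[\alpha])=-y \bmod P_j^+$.*

*Proof.* (a) Use $z=g_f$ as the vertical coordinate. This coordinate change is canonically isotopic to the identity. We have $g^+=z$ on $\{z\ge-\varepsilon\}$ for some $\varepsilon>0$. Choose $b$ so that $b'(z)$ has the sign of $z$ and equals $\pm1$ for $|z|\ge\varepsilon$. Put
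$$\gamma'=\alpha+d\big(b(z)+\rho f\big).$$

This form is compatible with $dg^+$:

* For $z\le-\varepsilon$ it equals $\alpha-dt$.
* For $z\ge-\varepsilon$ and $\rho$ locally equal to 1, it restricts on the levels of $g^+=z$ to the nonsingular form $\alpha+df$.
* In the remaining region, $\partial_z$ is positive on both forms.

A shear turns $(dg^+,\gamma')$ into an element of $\mathcal P_0$. Deforming $b$ to $z^2$ and $\rho$ to $\chi(z)$ deforms $\gamma'$ to $\sigma f$ through nonsingular forms. Hence $e[g^+]=\sigma[f]$.

(b) Represent $y$ by functions $g$ on the trivial cobordism $W_0$. Step 1 above gives form-preserving diffeomorphisms $\Phi:W_0\to W_f$, where $[f]=y\cdot[\alpha]$. Since $g_f\Phi\simeq g$, the pseudo-isotopy $\Phi$ represents $y$. We may take $g^+=t\circ\Phi^{-1}$, which represents $-y$. ∎

## 7. The Nil subgroup

**Lemma 7.** $P_j^\pm\subset\mathrm{Nil}_j$.

*Proof.* By symmetry it suffices to treat a compact family $g=t+f$ in $\mathcal C_0^+$. Compatibility is an open condition, so $dg$ is compatible with $d\theta$, where $\theta=\theta_i$ for some large $i$. Choose $\varepsilon>0$ with $dg+\lambda\,d\theta\ne0$ for all $\lambda\ge-\varepsilon$.

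On $M_m$, the function $\theta$ lifts to $\mathbb R/m\mathbb Z$. Consider the functions
$$G=t+\chi(\theta)f+b(\theta),\qquad 0\le\chi\le1,\quad|\chi'|\le2 .$$
There is a constant $\Lambda$, independent of $m$, such that $G$ has no critical points provided that:

* $b'\ge-\varepsilon$ everywhere;
* $b'\ge\Lambda$ wherever $\chi$ is not locally equal to 0 or 1.

Choose a path of functions $\chi$ from $1$ to $0$, each locally equal to 0 or 1 outside two unit intervals. For large $m$ there is a corresponding path of functions $b$. Indeed, the conditions on $b'$ are convex and leave room for $\int b'=0$.

At both ends of the path, scale $b$ to zero. After the shears that remove $b(\theta)$, this is a null-homotopy of the lifted family in $\mathcal C(M_m)$. ∎

Juxtaposition in the $s$-direction makes $\mathcal F_1$ an $H$-space. Lifting to a finite cover is additive.

**Lemma 8.** *Let $w:\Gamma\to\mathbb Z/m$ be onto. If $x\in\pi_j\mathcal F_1$ lifts to zero on the associated cyclic cover, then $mx=0$.*

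*Proof.* Choose $v_i\equiv w \pmod m$. Let $\mathcal H$ be the classifying space of bounded $h$-cobordisms on $F_\bullet\times\mathbb R$, with compact supports. Families are required to be boundedly locally trivial, and finitely many indices $i$ may be discarded.

The return map $\mu$ acts on $\mathcal H$. Let $\mathcal H^\mu$ be the space of homotopy fixed points. It classifies pairs $(U,\ U\cong\mu^*U)$. Slicing gives an additive map
$$\iota:\pi_j\mathcal F_1\to\pi_j\mathcal H^\mu .$$
Its kernel is trivial: for large $i$, the mapping torus turns a null-homotopy of $\iota x$ into one of $x$.

The cyclic cover is the pullback of $\mathbb R/m\mathbb Z\to\mathbb R/\mathbb Z$ along each $\theta_i$. So it has the same slices $F_i$, with return map $\mu^m$. By hypothesis, $\iota x$ therefore dies in $\pi_j\mathcal H^{\mu^m}$.

Use the exact sequence
$$\pi_{j+1}\mathcal H\xrightarrow{1-\mu}\pi_{j+1}\mathcal H\to\pi_j\mathcal H^\mu\to\pi_j\mathcal H$$
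and its analogue for $\mu^m$. They show that $\iota x$ comes from some $y\in\pi_{j+1}\mathcal H$ with
$$(1+\mu+\dots+\mu^{m-1})y\in\operatorname{im}(1-\mu^m)\subset\operatorname{im}(1-\mu).$$
Hence $my\in\operatorname{im}(1-\mu)$. So $\iota(mx)=0$, and $mx=0$. ∎

The cover $M_m$ is a tower of $k$ cyclic covers of degree $m$. So a class in $\pi_j\mathcal F_1$ that dies on $M_m$ is killed by $m^k$. Taking two consecutive values of $m$ gives:

$(*)$ *A class in $\pi_j\mathcal F_1$ that dies on $M_m$ for all large $m$ is zero.*

### Proof of Theorem A(2)

The action in Proposition 5 is free and $\tau$ is injective. So Lemma 6(b) gives $P_j^+\cap P_j^-=0$.

Consider the composite
$$\kappa:\pi_j\mathcal C_0\xrightarrow{e}\pi_j\mathcal N_1\to\pi_j\mathcal F_1\cong\pi_j\mathcal F_0 .$$
By Proposition 5 and Lemma 6(b), its kernel is $P_j^+\oplus P_j^-$. It commutes with lifting to finite covers, so $(*)$ gives $\mathrm{Nil}_j\subset\ker\kappa$. Lemma 7 gives the reverse inclusion.

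The exact sequence in Theorem A follows, since the involution exchanges the two summands. ∎

## 8. Proof of Corollary B

(1) Choose an embedded loop representing a primitive element of $\Gamma$, and let $T$ be a tubular neighbourhood of it. Some map $M\to S^1$ restricts to a homotopy equivalence on $T$. In these dimensions $\pi_0\mathcal C$ is a homotopy functor, so $\pi_0\mathcal C(T)$ injects into $\pi_0\mathcal C(M)$. By [HW], $\pi_0\mathcal C(T)$ is an infinite direct sum of copies of $\mathbb Z/2$.

Let $T'$ be the double of $T$. It is an $S^{n-1}$-bundle over $S^1$. A foliated $h$-cobordism on $T'$ is a bundle over $S^1$ of $h$-cobordisms on $S^{n-1}$. It is trivial by the theorems of Smale and Cerf [C]. So $\kappa=0$ for $T'$, and every class in $\pi_0\mathcal C(T')$ dies in all cyclic covers of large degree.

The inclusion $T\subset T'$ and its finite covers are $(n-2)$-connected, so they induce isomorphisms on $\pi_0\mathcal C$. The same vanishing therefore holds for $T$. The preimage of $T$ in $M_m$ is a union of cyclic covers of degree $m$. Hence $\pi_0\mathcal C(T)\subset\mathrm{Nil}_0$.

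Thus $\mathrm{Nil}_0$ is infinite. So is $P_0^-\cong P_0^+$, and it injects into $\pi_0\mathcal N_u$.

(2) A path of nonsingular forms remains nonsingular after adding a small $\eta$. This proves one direction.

Conversely, let $x=[g^+]$ represent $\tau(\alpha')$ as in Lemma 6. For small $\eta$, the same function represents the invariant of $\alpha'+\eta$ relative to $\alpha+\eta$. So $x\in P_0^+(\alpha+\eta)$ for arbitrarily small $\eta$ as in the statement.

The covers $M_m$ for $u$ factor through those for $u+[\eta]$. By Lemma 7, $x\in\mathrm{Nil}_0$ for the class $u$. Write $x=x^++x^-$ with $x^\pm\in P_0^\pm(\alpha)$. By openness of compatibility, $x^\pm\in P_0^\pm(\alpha+\eta)$ for all small $\eta$. Hence, for a suitable $\eta$,
$$x^-=x-x^+\in P_0^+(\alpha+\eta)\cap P_0^-(\alpha+\eta)=0 .$$
So $\tau(\alpha')=0$, and the forms are isotopic.

(3) By Lemma 6, $\tau$ commutes with finite covers. So if $\tau(\alpha')$ is represented in $\mathrm{Nil}_0$, Theorem A for $M_m$ shows that the lifts are isotopic for large $m$.

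Conversely, suppose the lifts are isotopic for all large $m$, and write $\alpha'=\alpha+df$. The class of $\sigma W_f$ dies on these covers, so it vanishes by $(*)$. Hence $\tau(\alpha')$ is represented in $\ker\kappa=\mathrm{Nil}_0$. ∎
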